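\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\hchi}{\widehat{\chi}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
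\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\hs}{e}

\begin{document}

\title[Semicontinuity of the normalized volume]{The normalized volume is lower semicontinuous in flat families over any Noetherian base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized volume is lower semicontinuous in every flat family of klt singularities over a Noetherian scheme. The base may have positive or mixed characteristic, and the family need not be $\bQ$-Gorenstein. The proof uses neither resolution of singularities nor vanishing theorems. Over a curve in characteristic zero, we also show that the volume drops strictly wherever the family fails to be $\bQ$-Gorenstein.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal $n$-dimensional variety over an algebraically closed field, $D$ an effective $\bQ$-divisor with $K_X+D$ $\bQ$-Cartier, and $x\in X$ a closed point. The \emph{normalized volume} of the singularity $x\in(X,D)$ is
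\[
\hvol(x,X,D):=\inf_v\ \max\{A_{X,D}(v),0\}^n\cdot\vol(v),
\]
where $v$ runs over the divisorial valuations centered at $x$, $A_{X,D}(v)$ is the log discrepancy, and $\vol(v)$ is the volume. For klt singularities in characteristic zero this is the invariant introduced by Li \cite{Li18}, since divisorial valuations suffice by \cite[Theorem 27]{Liu18}. The definition makes sense in every characteristic.

Blum and Liu \cite[Theorem 1]{BL21} proved that $\hvol$ is lower semicontinuous in $\bQ$-Gorenstein flat families of klt singularities over a normal variety of characteristic zero. In that setting Xu \cite{Xu20} showed that it is also constructible. Han, Liu and Qi \cite{HLQ} allowed real coefficients, and Chen \cite{Che} studied the families in which the volume is constant. All of this work is in characteristic zero, and assumes that the log canonical divisor of the \emph{total space} is $\bQ$-Cartier or $\bR$-Cartier. In mixed characteristic, Trung and Truong \cite{TT} recently proved that the Frobenius volumes of the reductions modulo $p$ of a complex klt singularity converge to its normalized volume as $p\to\infty$. Their result concerns a dense open subset of an arithmetic base. It does not cover a prescribed prime or a family in fixed characteristic $p$.

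We remove the assumptions on the characteristic, on the total space, and on the singularities of the base. In a \emph{flat family of singularities} (Definition \ref{d:family}) we ask only that each geometric fiber be a normal pair with $\bQ$-Cartier log canonical divisor, for instance a klt pair.

\begin{thm}\label{t:main}
Let $T$ be a Noetherian scheme, and let $(\cX,\cD)\to T$ with a section $\sigma$ be a flat family of singularities. Then the function
\[
t\longmapsto\hvol(t):=\hvol(\sigma(\bar t),\cX_{\bar t},\cD_{\bar t})
\]
is lower semicontinuous for the Zariski topology on $T$.
\end{thm}

Families with klt fibers that are not $\bQ$-Gorenstein occur already for surfaces. An example is the Artin component of the deformation space of $\frac14(1,1)$. In characteristic zero, the normalized volume detects such families.

\begin{thm}\label{t:strict}
In Theorem \ref{t:main}, let $T$ be a smooth curve with generic point $\eta$ over an algebraically closed field of characteristic zero. Let $o\in T$ be a closed point whose fiber is klt. If $K_{\cX}+\cD$ is not $\bQ$-Cartier at $\sigma(o)$, then $\hvol(o)<\hvol(\eta)$.
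\end{thm}

Theorem \ref{t:main} has the following consequences.

\begin{cor}\label{c:main}
\begin{enumerate}
\item For a pair $(X,D)$ of dimension $n$ over any algebraically closed field, the function $x\mapsto\hvol(x,X,D)$ is lower semicontinuous and at most $n^n$.
\item For a flat family of singularities over a nonempty open subset of $\Spec\bZ$ with generic point $\eta$, we have $\hvol(p)\le\hvol(\eta)$ at every prime $p$ of the base, and $\hvol(p)\to\hvol(\eta)$ as $p\to\infty$.
\end{enumerate}
\end{cor}

For a klt generic fiber, the limit in (2) can also be deduced from \cite{TT}. The new point is that the inequality holds at every prime. We do not prove constructibility of $\hvol$, or Theorem \ref{t:strict}, in positive characteristic.

\medskip

The closest earlier results on specialization concern the klt property and log canonical thresholds. Sato and Takagi showed that klt singularities in characteristic zero deform to klt singularities when the generic fiber is $\bQ$-Gorenstein \cite{ST22}. They obtained analogous results for strongly $F$-regular special fibers in \cite{ST21}. Our proof of Theorem \ref{t:strict} adapts their method. Zhu \cite{Zhu} studied log canonical thresholds on smooth varieties in positive characteristic using jet schemes.

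Like \cite{BL21}, we start from the flat limits of the ideals of a valuation $v$. These define a filtration on the special fiber, from which we must extract a valuation of log discrepancy at most $A(v)+\epsilon$. To do so we express the log discrepancy of $v$ through inequalities for generalized Wronskians, a classical tool from the theory of Weierstrass points and from Diophantine approximation. These inequalities survive reduction, and they bound log discrepancies on the Shilov boundary of the limit filtration (Theorem \ref{t:key}). When the family is not $\bQ$-Gorenstein, we add a boundary that makes it so. A length count shows that this boundary can be chosen to have almost no effect on the comparison (Theorem \ref{t:spec}).

To pass from specialization to the Zariski topology, we take an ultralimit of valuations on a dense set of fibers. Ultraproducts were used in a similar way for log canonical thresholds in \cite{dFM}. The limit is controlled by two estimates with explicit constants (Proposition \ref{p:colength} and Theorem \ref{t:proper}).

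\medskip

Section \ref{s:prelim} fixes notation. Section \ref{s:wronskian} treats Wronskians, Section \ref{s:uniform} the two estimates, and Section \ref{s:spec} specialization. The results above are proved in Section \ref{s:proofs}. Appendix \ref{s:app} contains an auxiliary statement that replaces arbitrary valuations by divisorial ones.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
The field $\bk$ is algebraically closed of any characteristic. A \emph{pair} $(X,D)$ consists of a normal variety of dimension $n\ge1$ over $\bk$ and an effective $\bQ$-divisor such that $K_X+D$ is $\bQ$-Cartier. A \emph{singularity} is a pair with a closed point $x$.

Working locally, we assume that $X=\Spec R$ and that $\cO_X(r(K_X+D))$ has a generator $s$ for some $r\geq 1$. We view $s$ as a rational $r$-canonical form with divisor $-rD$. We write $K$ for the function field and $\fm\subset R$ for the ideal of $x$. For $y=(y_1,\dots,y_n)$ put
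\[
dy=dy_1\wedge\dots\wedge dy_n,\qquad \dlog y=\frac{dy}{y_1\cdots y_n},\qquad J(y)=\frac{(dy)^r}{s}.
\]
If $y\in R^n$, then $J(y)\in R$. A nonzero $c\in R$ is \emph{admissible} if $X\setminus V(c)$ is smooth and disjoint from the support of $D$.

\subsection{Valuations}
Valuations on $K$ are real-valued and trivial on $\bk$. They carry the topology of pointwise convergence. A valuation is \emph{divisorial} if it is a positive rational multiple of $\ord_E$ for a prime divisor $E$ on a normal model of $K$. For a valuation $w$ and a rational $r$-canonical form $\omega$, set
\[
A(w;\omega):=\sup_y\, w\big(\omega/(\dlog y)^r\big)\in\bR\cup\{\infty\},
\]
where $y\in(K^\times)^n$ and $dy\neq0$. This is an additive form of Temkin's K\"ahler seminorm \cite{Tem}. It is lower semicontinuous in $w$, and
\[
A(w;f\omega)=w(f)+A(w;\omega),\qquad A(w;\omega^j)=jA(w;\omega).
\]
Thus it is finite either for all nonzero $\omega$ or for none. In the first case we call $w$ \emph{of finite discrepancy}.

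The form $\dlog y$ has at most a simple pole along a prime divisor $E$. It has exactly a simple pole if $y$ is a system of \'etale coordinates in which $E=(y_1=0)$. Hence $A(\ord_E;\omega)=\ord_E(\omega)+r$. So for valuations $w\ge0$ on $R$, the formula
\[
A(w)=A_{X,D}(w):=A(w;s)/r
\]
extends the usual log discrepancy of divisorial valuations. The next statement is proved in Appendix \ref{s:app}.

\begin{prop}\label{p:approx}
Let $w$ be a nontrivial valuation of finite discrepancy on $K$. There is a net of divisorial valuations $v_i\to w$ such that $\limsup A(v_i;\omega)\le A(w;\omega)$ for every pluricanonical form $\omega$.
\end{prop}

\subsection{Filtrations}
A \emph{filtration} is a function $\chi\colon R\to[0,\infty]$ with $\chi(0)=\infty$, $\chi(1)=0$, and
\[
\chi(f+g)\ge\min\{\chi(f),\chi(g)\},\qquad \chi(fg)\ge\chi(f)+\chi(g).
\]
It is a \emph{semivaluation} if the last inequality is always an equality. Put $\hchi(f)=\lim_j\chi(f^j)/j$. The set $\cM(\chi)$ of semivaluations $w\ge\chi$ is nonempty and compact, and
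\begin{equation}\label{e:spectral}
\hchi(f)=\min_{w\in\cM(\chi)}w(f).
\end{equation}
These are \cite[Theorems 1.2.1 and 1.3.1]{Ber}, applied to the separated completion of $R$ for the seminorm $\exp(-\chi)$. In particular $\hchi$ is a filtration.

Let $\fa_\lambda(\chi)=\{f:\chi(f)\ge\lambda\}$ and $\ell_\chi(\lambda)=\dim_\bk R/\fa_\lambda(\chi)$. We say that $\chi$ is \emph{centered at $x$} if $\chi>0$ on $\fm$. Write $\hs$ for the Hilbert--Samuel multiplicity. For $\chi$ centered at $x$, Cutkosky's theorem \cite{Cut} gives
\begin{equation}\label{e:volmult}
\vol(\chi):=\lim_{\lambda\to\infty}\frac{n!\,\ell_\chi(\lambda)}{\lambda^n}
=\lim_{m\to\infty}\frac{\hs(\fa_m(\chi))}{m^n}=\inf_{m\geq 1}\frac{\hs(\fa_m(\chi))}{m^n}.
\end{equation}
It follows that
\begin{equation}\label{e:volhat}
\vol(\hchi)=\vol(\chi).
\end{equation}
Indeed, the $j$-th powers of generators of $\fa_{m+1}(\hchi)$ lie in $\fa_{jm}(\chi)$ for $j\gg0$. So $j^n\hs(\fa_{m+1}(\hchi))\ge(jm)^n\vol(\chi)$, which gives $\vol(\hchi)\geq\vol(\chi)$. The other inequality holds because $\hchi\ge\chi$.

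\begin{lem}\label{l:jac}
Let $c$ be admissible, let $a\in\bR$, and let $w$ be a semivaluation with $w(c)<\infty$. Then $w$ is a valuation with $A(w)\le a$ if and only if
\begin{equation}\label{e:jac}
w(J(y))\ge r\big(w(y_1)+\dots+w(y_n)-a\big)\quad\text{for all }y\in R^n.
\end{equation}
\end{lem}

\begin{proof}
Suppose that the prime ideal $P=\{w=\infty\}$ is nonzero. Choose a smooth closed point of $V(P)\setminus V(c)$, and local coordinates $y\in R^n$ on $X$ at this point with $y_1\in P$. Then $J(y)$ is a unit there, so $J(y)\notin P$ and \eqref{e:jac} fails.

Now let $w$ be a valuation. Each $\dlog y$ is a signed sum of forms $\dlog y'$ with $y'\in R^n$. So the supremum defining $A(w;s)$ may be taken over $y\in R^n$. It remains to note that $w(s/(\dlog y)^r)=r\sum w(y_i)-w(J(y))$.
\end{proof}

\subsection{Normalized volumes of singularities}
Arbitrary valuations can be used to bound $\hvol$ from above.

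\begin{lem}\label{l:div}
Let $w$ be a valuation centered at $x$ with $A(w)<\infty$. For $0\ne c\in R$ and $\epsilon>0$, there is a divisorial valuation $v$ centered at $x$ with
\[
A(v)\le A(w)+\epsilon,\qquad v(c)\le w(c)+\epsilon,\qquad \vol(v)\le\vol(w)+\epsilon.
\]
In particular, $\hvol(x,X,D)\le\max\{A(w),0\}^n\vol(w)$.
\end{lem}

\begin{proof}
Take $v_i\to w$ as in Proposition \ref{p:approx}. The $\bk$-algebra $R$ is generated by finitely many elements of $\fm$, so $v_i$ is eventually centered at $x$. For fixed $m\geq2$, eventually $v_i\ge m-1$ on $\fa_m(w)$. Then $\vol(v_i)\le\hs(\fa_m(w))/(m-1)^n$. Now apply \eqref{e:volmult}.
\end{proof}

\subsection{Flat families of singularities}

\begin{defn}\label{d:family}
A \emph{flat family of singularities} over a Noetherian scheme $T$ consists of:
\begin{itemize}
\item a flat morphism $\cX\to T$ of finite type, whose geometric fibers are normal varieties of dimension $n$, with a section $\sigma$;
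\item an open set $\cU\subset\cX$, smooth over $T$, whose complement has codimension at least two in every fiber;
\item a nonnegative rational multiple $\cD$ of a relative effective Cartier divisor on $\cU$.
\end{itemize}
We write $\cD_{\bar t}$ for the closure in $\cX_{\bar t}$ of the restriction of $\cD$. We require $K_{\cX_{\bar t}}+\cD_{\bar t}$ to be $\bQ$-Cartier for every $t\in T$.
\end{defn}

The families of \cite{BL21} are of this kind, with $\cU$ the smooth locus of the morphism. After any base change $T'\to T$ we have
\begin{equation}\label{e:hartogs}
\iota_*\cO_{\cU_{T'}}=\cO_{\cX_{T'}},
\end{equation}
where $\iota$ is the inclusion. For Noetherian $T'$ this holds because flatness gives depth at least two at the points outside $\cU_{T'}$. The general case follows by taking filtered colimits.

\section{Wronskians and log discrepancies}\label{s:wronskian}

\subsection{Generalized Wronskians}
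Let $U$ be smooth of relative dimension $n$ over a ring, and let $I$ be the ideal of the diagonal. Consider the sheaf of principal parts $P^m=\cO_{U\times U}/I^{m+1}$, an $\cO_U$-algebra through the first factor. For a function $f$, put $\tau(f)=1\otimes f$ and $\delta f=\tau(f)-f\in I$. Throughout the paper,
\[
M=\binom{m+n}{n},\qquad N=\sum_{|\alpha|\le m}\alpha_1=\frac{mM}{n+1},
\]
where $\alpha\in\bZ_{\ge0}^n$. The sheaf $P^m$ has a filtration with quotients $\mathrm{Sym}^i\Omega_U$ for $0\le i\le m$. So it is locally free of rank $M$, and $\det P^m\cong\omega_U^{N}$. The \emph{Wronskian} of $f=(f_1,\dots,f_M)$ is
\[
W(f)=\tau(f_1)\wedge\dots\wedge\tau(f_M)\in\omega_U^N.
\]
It is additive in each entry and commutes with base change.

Multiplication by $\tau(g)$ on $P^m$ has determinant $g^M$. If $y$ is a system of \'etale coordinates, the elements $\tau(y^\alpha)$ and the basis $(\delta y)^\alpha$ differ by a unitriangular matrix. Therefore
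\begin{equation}\label{e:monomial}
W\big((g^my^\alpha)_{|\alpha|\le m}\big)=\pm g^{mM}(dy)^N=\pm(g^{n+1}dy)^N.
\end{equation}

\begin{lem}\label{l:wronskian}
Let $v$ be a divisorial valuation on $K$ and let $f_1,\dots,f_M\in K$. Let each $\zeta_i$ be a product, possibly empty, of elements $\delta u$ with $v(u)\ge0$. Then
\[
A\big(v;\zeta_1\tau(f_1)\wedge\dots\wedge\zeta_M\tau(f_M)\big)\ge\sum_i v(f_i).
\]
In particular $A(v;W(f))\ge\sum v(f_i)$.
\end{lem}

\begin{proof}
We may assume that $v=\ord_E$. Let $\cO_v$ be its valuation ring. Choose \'etale coordinates $z$ near the generic point of $E$ with $E=(z_1=0)$. Let $\Lambda\subset P^m\otimes K$ be the $\cO_v$-subalgebra generated by $\delta z_1/z_1,\delta z_2,\dots,\delta z_n$. It contains $\tau(\cO_v)$, hence the $\zeta_i$. The element $\tau(z_1)/z_1=1+\delta z_1/z_1$ is a unit of $\Lambda$. So $\tau(f)\in f\Lambda$ for all $f\in K$. Finally, $\det\Lambda$ is generated by $(dz/z_1)^N$, and $A(v;dz/z_1)=0$.
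\end{proof}

\subsection{From filtrations to valuations}

\begin{defn}
Let $a\in\bR$. A filtration $\chi$ on $R$ is \emph{$a$-bounded} for $(X,D)$ if
\[
\chi\big(W(f)/s^{N/r}\big)\ge\sum_{i=1}^M\chi(f_i)-aN
\]
for all $m$ divisible by $(n+1)r$ and all $f\in R^M$.
\end{defn}

For such $m$ the integer $N$ is divisible by $r$, and $W(f)/s^{N/r}\in R$ because $D$ is effective.

\begin{thm}\label{t:key}
Let $\chi$ be $a$-bounded, and let $c$ be admissible with $\hchi(c)<\infty$. Then there is a valuation $w\ge\chi$ with $w(c)=\hchi(c)$ and $A_{X,D}(w)\le a$.
\end{thm}

\begin{proof}
We first show that for $g\in R$ and $y\in R^n$,
\begin{equation}\label{e:step1}
\hchi\big(g^{r(n+1)}J(y)\big)\ge r\Big(\hchi(g)+\sum_{i=1}^n\hchi(gy_i)-a\Big).
\end{equation}
We may assume $dy\neq0$. Put $z_0=g$ and $z_i=gy_i$, and take real numbers $\lambda_i<\hchi(z_i)$. There is a constant $C$ with $\chi(z_i^j)\ge j\lambda_i-C$ for all $i$ and all $j\ge0$. The elements $g^my^\alpha$ are the $M$ monomials of degree $m$ in $z_0,\dots,z_n$. The exponents of each $z_i$ in these monomials add up to $N$. So \eqref{e:monomial} and $a$-boundedness give
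\[
\frac Nr\,\hchi\big(g^{r(n+1)}J(y)\big)\ge N\sum_{i=0}^n\lambda_i-(n+1)CM-aN.
\]
Since $M/N\to0$ as $m\to\infty$, this proves \eqref{e:step1}.

Call a closed subset $\Sigma\subset\cM(\chi)$ a \emph{boundary} if for each $f\in R$ the minimum in \eqref{e:spectral} is attained on $\Sigma$. By compactness and Zorn's lemma there is a minimal boundary $\Sigma$. Choose $w\in\Sigma$ with $w(c)=\hchi(c)$. By Lemma \ref{l:jac} it suffices to check \eqref{e:jac}.

Suppose that \eqref{e:jac} fails for some $y$. Then there are real numbers $\lambda_1,\dots,\lambda_n$ such that the open set
\[
\Omega=\Big\{u\in\Sigma:\ u(y_i)>\lambda_i\text{ for all }i,\quad u(J(y))<r\Big(\sum\lambda_i-a\Big)\Big\}
\]
contains $w$. By minimality, $\Sigma\setminus\Omega$ is not a boundary. So there is $g\in R$ such that $\gamma:=\hchi(g)$ is finite and $u(g)>\gamma$ on the compact set $\Sigma\setminus\Omega$. (Take $g=1$ if this set is empty.) After replacing $g$ by a power, we have $u(g)\ge\gamma+\max_i\lambda_i$ on $\Sigma\setminus\Omega$.

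Now $u(gy_i)\ge\gamma+\lambda_i$ holds both on $\Omega$ and on its complement. Hence $\hchi(gy_i)\ge\gamma+\lambda_i$. Choose $u\in\Sigma$ with $u(g)=\gamma$; necessarily $u\in\Omega$. By \eqref{e:step1},
\[
r(n+1)\gamma+u(J(y))\ge r\Big((n+1)\gamma+\sum\lambda_i-a\Big).
\]
This contradicts $u\in\Omega$.
\end{proof}

\section{Uniform estimates for volumes}\label{s:uniform}

\subsection{Approximation of volumes by colengths}
The first estimate is a length version of the uniform approximation theorem of Ein, Lazarsfeld and Smith \cite{ELS}; compare \cite[Section 4]{BL21}.

\begin{prop}\label{p:colength}
Let $v$ be a divisorial valuation centered at $x$. Let $y\in R^n$ satisfy $dy\ne0$, and put $b=A(v;dy)\geq0$. Then
\[
n!\,\ell_v(\lambda)\le(\lambda+b)^n\vol(v)\quad\text{for all }\lambda>0.
\]
In particular $\vol(v)>0$.
\end{prop}

\begin{proof}
Assume first that $\bk$ has characteristic $p$, and let $q=p^e$. Let $H\subset R$ be a linear complement of $\fa_\lambda(v)$. The monomials $y^\alpha$ with $0\le\alpha_i<q$ form a basis of $K$ over $K^q$. So the elements $f=\sum g_\alpha^qy^\alpha$ with $g_\alpha\in H$ form a subspace of $R$ of dimension $q^n\ell_v(\lambda)$. The Cartier operator $\mathsf C$ recovers the coefficients:
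\[
g_\alpha\,dy=\mathsf C^e\Big(f\prod_iy_i^{q-1-\alpha_i}\,dy\Big).
\]
Lemma \ref{l:cartier} gives $v(g_\alpha)+b\ge v(f)/q$. If $f\ne0$, then some $g_\alpha$ has $v(g_\alpha)<\lambda$, so $v(f)<q(\lambda+b)$. Thus $q^n\ell_v(\lambda)\le\ell_v(q(\lambda+b))$, and we let $q\to\infty$.

In characteristic zero, we may assume $v=\ord_E$. Choose a birational morphism $Y\to X$ from a smooth affine variety on which $E=(z=0)$ is smooth and $dy/z^{b-1}$ generates $\omega_Y$. Spread out these data over a finitely generated subring $B\subset\bk$. Each geometric closed fiber then carries a divisorial valuation $v'$ with the same $b$.

For an integer $m$, the number $\ell_v(m)$ is the rank of $R\to\cO(Y)/(z^m)$, and likewise for $v'$. The modules $\cO(Y_B)/(z^m)$ are flat over $B$. So elements that are linearly independent in a closed fiber are independent in the generic fiber \cite[Theorem 7.10]{Mat}. Hence $\ell_{v'}(m)\le\ell_v(m)$ for all $m$, and $\vol(v')\le\vol(v)$. For the given $\lambda$, generic freeness gives $\ell_{v'}(\lambda)=\ell_v(\lambda)$ on a general closed fiber. The inequality for $v$ now follows from the one for $v'$.
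\end{proof}

\subsection{A substitute for the properness estimate}
For an admissible $c\in\fm$ and a positive integer $k$, set
\[
\hvol_{c,k}(x,X,D):=\inf_v\ \max\{A(v),v(c)/k\}^n\cdot\vol(v),
\]
where $v$ runs over the divisorial valuations centered at $x$. The following theorem plays the role of the Izumi and properness estimates of \cite[Section 5]{BL21}.

\begin{thm}\label{t:proper}
Let $\mu$ be the multiplicity of the local ring $\cO_{X,x}/(c)$. If $k\ge\mu$, then
\[
\hvol_{c,k}(x,X,D)\le\max\Big\{\hvol(x,X,D),\ \frac{n(n+1)^n\mu}{k}\Big\}.
\]
\end{thm}

For the proof, let $v$ be a divisorial valuation centered at $x$. For $\epsilon>0$, define a filtration by
\[
\chi_\epsilon(f)=\sup\Big\{\lambda:\ f\in\sum_{i\ge0}\fm^i\,\fa_{\lambda-i\epsilon}(v)\Big\}.
\]
It is nondecreasing in $\epsilon$. It satisfies $\chi_\epsilon\ge v$, and $\chi_\epsilon\ge\epsilon$ on $\fm$.

\begin{lem}\label{l:sum}
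The filtration $\chi_\epsilon$ is $(A(v)+n\epsilon)$-bounded.
\end{lem}

\begin{proof}
By additivity of $W$, it suffices to take $f_i=h_iu_{i1}\cdots u_{id_i}$ with $h_i\in R$ and $u_{il}\in\fm$, and to prove
\begin{equation}\label{e:sum}
\chi_\epsilon\big(W(f)/s^{N/r}\big)\ge\sum_i\big(v(h_i)+d_i\epsilon\big)-N(A(v)+n\epsilon).
\end{equation}
Substitute $\tau(u_{il})=u_{il}+\delta u_{il}$ and expand. Each term of $W(f)$ has the form $u\cdot\omega$, where
\[
\omega=\zeta_1\tau(h_1)\wedge\dots\wedge\zeta_M\tau(h_M).
\]
Here $\zeta_i$ is a product of $e_i$ of the $\delta u_{il}$, and $u$ is a product of $\sum(d_i-e_i)$ elements of $\fm$. Since $\zeta_i\in I^{e_i}$, the form $\omega$ vanishes unless $\sum e_i\le\sum_{|\alpha|\le m}|\alpha|=nN$. It is regular on the smooth locus, so $\omega/s^{N/r}\in R$. By Lemma \ref{l:wronskian}, $v(\omega/s^{N/r})\ge\sum v(h_i)-NA(v)$. Thus every term satisfies the bound \eqref{e:sum}.
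\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proper}]
If $A(v)\ge v(c)/k$ for all $v$, then $\hvol_{c,k}=\hvol$. Otherwise fix $v$ with $A(v)<\epsilon_0:=v(c)/k$, and put $\phi(\epsilon)=\hchi_\epsilon(c)/\epsilon$. Then $\phi(\epsilon_0)\ge k$ and $\phi(2\epsilon)\ge\phi(\epsilon)/2$.

Izumi's theorem \cite{Ree,HS} gives a constant $C$, depending on $v$, with $v\le C\ord_\fm$. For $\epsilon\ge C$ we then have $\chi_\epsilon\le\epsilon\ord_\fm$. Moreover $\ord_\fm(c^j)$ is at most the multiplicity $j\mu$ of $\cO_{X,x}/(c^j)$, by \cite[Theorem 14.9]{Mat}. So $\phi(\epsilon)\le\mu\le k$ for $\epsilon\ge C$.

Let $\epsilon$ be the first of the numbers $\epsilon_0,2\epsilon_0,4\epsilon_0,\dots$ with $\phi(\epsilon)\le2k$. Then $k\le\phi(\epsilon)\le2k$. Apply Lemma \ref{l:sum} and Theorem \ref{t:key} to $\chi_\epsilon$, and divide the resulting valuation by $\epsilon$. We obtain a valuation $w$ centered at $x$ with
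\[
w\ge1\text{ on }\fm,\qquad k\le w(c)\le2k,\qquad A(w)\le n+1.
\]
Since $\fa_{jk}(w)\supset(c^j)+\fm^{jk}$, we have $\ell_w(jk)\le j\dim_\bk R/((c)+\fm^{jk})$. Letting $j\to\infty$ gives $\vol(w)\le n\mu/k$. Also $\max\{A(w),w(c)/k\}\le n+1$. Lemma \ref{l:div} completes the proof.
\end{proof}

\section{Normalized volumes under specialization}\label{s:spec}

\begin{thm}\label{t:spec}
Let $(\cX,\cD)\to T$ with a section $\sigma$ be a flat family of singularities. Let $o\in T$ be a specialization of $\eta\in T$, and let $\bK$ be any algebraically closed extension of $\kappa(\eta)$. Then
\[
\hvol(o)\le\hvol(\sigma_\bK,\cX_\bK,\cD_\bK).
\]
\end{thm}

\subsection{The limit filtration}\label{ss:limit}
Choose a valuation ring $V$ of $\bK$ that dominates the local ring of $\overline{\{\eta\}}$ at $o$ and has residue field $\bk=\overline{\kappa(o)}$. Make the base change to $V$. After shrinking around the section, we may assume that $\cX=\Spec\cR$, and that the special fiber $x\in(X=\Spec R,D)$ has a generator $s$ as in Section \ref{s:prelim}. We choose $r$ so that, in addition, $r\cD$ is Cartier on $\cU$ and $r(K_{\cX_\bK}+\cD_\bK)$ is Cartier. Let $s_\bK$ be a local generator of the latter at $\sigma_\bK$. We do not assume that $s$ lifts to the family.

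Let $v=\ord_E$ be a divisorial valuation on $\cX_\bK$ centered at $\sigma_\bK$. Define a filtration on $R$ by
\[
\chi(f)=\sup\{v(F):\ F\in\cR\text{ lifts }f\}.
\]
Elements of $\fm$ have lifts vanishing on the section, so $\chi\ge1$ on $\fm$. The $V$-module $\cR/(\cR\cap\fa_\lambda(v))$ is finitely generated and torsion-free, hence free of rank $\ell_v(\lambda)$. Its reduction is $R/\fa_\lambda(\chi)$. So $\ell_\chi=\ell_v$, and \eqref{e:volhat} gives
\begin{equation}\label{e:samevol}
\vol(\hchi)=\vol(\chi)=\vol(v)>0.
\end{equation}

\subsection{A boundary adapted to the valuation}
Consider the line bundle $\cL=\omega_{\cU/V}^r(r\cD)$ on $\cU$, and put $S_j=H^0(\cU,\cL^{-j})$. For $\xi\in S_j$ we write
\[
\bar\xi:=(\xi|_{\cU\cap X})\cdot s^j\in R,\qquad v(\xi):=v(\xi\cdot s_\bK^j).
\]
Fix an admissible $c\in\fm$ and a number $0<\epsilon<1$.

\begin{lem}\label{l:boundary}
There are $j\ge1$ and $\xi\in S_j$ such that $\hchi(c\bar\xi)$ is finite and less than $v(\xi)+j\epsilon$.
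\end{lem}

\begin{proof}
Let $\fb_j=\{\bar\xi:\xi\in S_j\}$. This is an ideal of $R$ containing $\fb_1^j$. Since $\cU$ is quasi-affine, $\cL^{-1}$ is globally generated. So $V(\fb_1)\subset X\setminus\cU$ has codimension at least two.

Suppose that the lemma fails, so that $\hchi(c\bar\xi)\ge v(\xi)+j\epsilon$ for all $j$ and $\xi\in S_j$. Fix a positive integer $d$, and set
\[
Q=S_j/\{\xi:v(\xi)\ge dj\},\qquad \mathfrak h=\fa_{(d+\epsilon)j}(\hchi).
\]
Multiplication by $s_\bK^j$ embeds the $V$-module $Q$ in a $\bK$-vector space of dimension $\ell_v(dj)$. So any $\ell_v(dj)+1$ elements of $Q$ satisfy a $V$-linear relation with a unit coefficient. This gives $\dim_\bk Q\otimes_V\bk\le\ell_v(dj)$.

By our assumption, $\xi\mapsto c\bar\xi$ induces a surjection $Q\otimes_V\bk\to(c\fb_j+\mathfrak h)/\mathfrak h$. Since $\mathfrak h\supset\fm^{(d+1)j}$, we get
\begin{equation}\label{e:count}
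\ell_{\hchi}((d+\epsilon)j)\le\ell_v(dj)+\dim_\bk\frac{R}{(c)+\fm^{(d+1)j}}+\dim_\bk\frac{R}{\fb_1^j+\fm^{(d+1)j}}.
\end{equation}
For fixed $d$, the middle term on the right is $O(j^{n-1})$. The last term is zero unless $\fb_1\subset\fm$. In that case choose $b,b'\in\fb_1$ with $\dim\cO_{X,x}/(b,b')=n-2$. The ring $R/(b^j,b'^j)$ has a filtration by $j^2$ quotients of $R/(b,b')$. So the last term is at most $Cj^2((d+1)j)^{n-2}$, with $C$ independent of $d$ and $j$.

Divide \eqref{e:count} by $j^n/n!$ and let $j\to\infty$. By \eqref{e:samevol},
\[
\big((d+\epsilon)^n-d^n\big)\vol(v)\le n!\,C(d+1)^{n-2}.
\]
The left side is at least $n\epsilon d^{n-1}\vol(v)$, so this is false for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Take $\xi\in S_j$ as in Lemma \ref{l:boundary}. Then $\bar\xi\ne0$. Put
\[
D'=D+\frac1{rj}\operatorname{div}(\bar\xi),\qquad s'=\frac{s^j}{\bar\xi},\qquad a=A(v)-\frac{v(\xi)}{rj}.
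\]
The form $s'$ generates $\cO_X(rj(K_X+D'))$, and $c\bar\xi$ is admissible for $(X,D')$.

We claim that $\chi$ is $a$-bounded for $(X,D')$. Let $m$ be divisible by $(n+1)rj$, and let $F\in\cR^M$ lift $f\in R^M$. The relative Wronskian $W(F)$ is a section of $\omega_{\cU/V}^N\subset\cL^{N/r}$. By \eqref{e:hartogs},
\[
G:=W(F)\cdot\xi^{N/(rj)}\in H^0(\cU,\cO_\cU)=\cR.
\]
This function lifts $W(f)/s'^{N/(rj)}$. Lemma \ref{l:wronskian}, applied on $\cX_\bK$, gives
\[
v(G)=v\big(W(F)/s_\bK^{N/r}\big)+\frac N{rj}v(\xi)\ge\sum v(F_i)-aN.
\]
Taking the supremum over all lifts proves the claim.

Theorem \ref{t:key} now gives a valuation $w\ge\chi$ with $w(c\bar\xi)=\hchi(c\bar\xi)$ and $A_{X,D'}(w)\le a$. It is centered at $x$, and $\vol(w)\le\vol(\chi)=\vol(v)$. Since $w(\bar\xi)\le w(c\bar\xi)<v(\xi)+j\epsilon$, we have
\[
A_{X,D}(w)=A_{X,D'}(w)+\frac{w(\bar\xi)}{rj}\le A(v)+\frac{\epsilon}{r}.
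\]
Apply Lemma \ref{l:div} and let $\epsilon\to0$. We find $\hvol(x,X,D)\le\max\{A(v),0\}^n\vol(v)$. As $v$ was arbitrary, the theorem follows.
\end{proof}

\section{Proofs and applications}\label{s:proofs}

\subsection{Semicontinuity}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\beta\ge0$ and $Z=\{t\in T:\hvol(t)\le\beta\}$. We must show that $Z$ is closed. Replace $T$ by an irreducible component of $\overline Z$ with its reduced structure. Then $T$ is integral, $Z$ is dense, and we must show $Z=T$. Let $\eta$ be the generic point and fix $\epsilon>0$. By Theorem \ref{t:spec}, it suffices to find an algebraically closed extension $\bK$ of $\kappa(\eta)$ with
\begin{equation}\label{e:goal}
\hvol(\sigma_\bK,\cX_\bK,\cD_\bK)\le\beta+\epsilon.
\end{equation}

For this purpose we may shrink $T$, and shrink $\cX$ around the section. The divisor $K_{\cX_\eta}+\cD_\eta$ is $\bQ$-Cartier by flat descent. Spreading out from $\eta$, we may therefore assume the following.
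\begin{itemize}
\item $T=\Spec B$ and $\cX=\Spec\cR$.
\item For some $r$, the line bundle $\omega_{\cU/T}^r(r\cD)$ has a nowhere vanishing section $s$.
\item Some $c\in\cR$ vanishes on the section and is admissible on every geometric fiber.
\item The multiplicities of the rings $\cO_{\cX_{\bar t},\sigma(\bar t)}/(c)$ are bounded by an integer $\mu$.
\end{itemize}
The last condition follows from generic freeness for the associated graded ring of $\cR/(c)$ along the section.

Choose $k\ge\mu$ with $n(n+1)^n\mu/k<\epsilon$. By Theorem \ref{t:proper} and rescaling, each $t\in Z$ admits a divisorial valuation $v_t$ on $\cX_{\bar t}$, centered at $\sigma(\bar t)$, with
\[
A(v_t)\le1,\qquad v_t(c)\le k,\qquad \vol(v_t)\le\beta+\epsilon.
\]

Choose an ultrafilter on $Z$ containing $Z\cap T'$ for every nonempty open $T'\subset T$. Limits and the words ``almost all'' refer to this ultrafilter. Let $\bK$ be the ultraproduct of the fields $\overline{\kappa(t)}$. It is algebraically closed, and $B\to\bK$ is injective. An element $f=\sum F_i\otimes a_i$ of $R_\bK=\cR\otimes_B\bK$ gives functions $f_t=\sum F_i\otimes a_{i,t}$ on $\cX_{\bar t}$, well defined for almost all $t$. Define a semivaluation on $R_\bK$ by
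\[
w(f)=\lim_t v_t(f_t)\in[0,\infty].
\]

Let $y\in R_\bK^n$. By \eqref{e:hartogs}, $J(y)$ is a polynomial, with coefficients in $\cR$, in the scalars $a_i$ that occur in $y$. So $J(y)_t=J(y_t)$ for almost all $t$. Each $v_t$ satisfies \eqref{e:jac} with $a=1$, hence so does $w$. Since $w(c)\le k$, Lemma \ref{l:jac} shows that $w$ is a valuation with $A(w)\le1$.

Fix $y\in R_\bK^n$ with $dy\neq0$. The number $b=2+w(J(y))/r$ is finite, and for almost all $t$ we have
\[
A(v_t;dy_t)=A(v_t)+v_t(J(y_t))/r\le b.
\]
By Proposition \ref{p:colength}, $n!\,\ell_{v_t}(\lambda)\le(\lambda+b)^n(\beta+\epsilon)$ for these $t$ and all $\lambda>0$.

Now let $f_1,\dots,f_d\in R_\bK$ with $n!\,d>(\lambda+b)^n(\beta+\epsilon)$. For almost all $t$, some nontrivial linear combination of the $f_{i,t}$ lies in $\fa_\lambda(v_t)$. The coefficients define elements of $\bK$, not all zero, and the corresponding combination of the $f_i$ lies in $\fa_\lambda(w)$. Therefore
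\[
n!\,\ell_w(\lambda)\le(\lambda+b)^n(\beta+\epsilon)\quad\text{for all }\lambda>0.
\]
In particular, the prime ideal $\{w>0\}$ has finite colength and so is maximal. If $f$ does not vanish at $\sigma_\bK$, then $v_t(f_t)=0$ for almost all $t$, and $w(f)=0$. Hence $w$ is centered at $\sigma_\bK$, and $\vol(w)\le\beta+\epsilon$. Lemma \ref{l:div} gives \eqref{e:goal}.
\end{proof}

\subsection{Families that are not $\bQ$-Gorenstein}
The next proof combines a vanishing theorem with Nakayama's lemma, following Sato and Takagi \cite{ST21,ST22}. Unlike the proof of Theorem \ref{t:main}, it uses resolution of singularities.

\begin{proof}[Proof of Theorem \ref{t:strict}]
We may assume that $\cX$ is affine; it is a normal variety. Let $x\in(X,D)$ be the fiber over $o$, and choose $r$ and $s$ as in Section \ref{ss:limit}. The sheaf $\cL=\cO_\cX(r(K_\cX+\cD))$ is reflexive, so $\cL|_X$ is torsion-free. Thus $\cL|_X=\fb\cdot s$ for an ideal $\fb\subset R$. Since $\cL$ is not invertible at $x$, Nakayama's lemma gives $\fb\subset\fm$.

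Let $u$ run over the divisorial valuations on $X$ centered at $x$, and put
\[
\beta=\inf_u\big(A(u)+u(\fm)/r\big)^n\vol(u).
\]
By \cite{Li18}, $\hvol(o)>0$ and there is $C>0$ with $A(u)^n\vol(u)\ge CA(u)/u(\fm)$ for all $u$. So $u(\fm)/A(u)\ge C/(2\hvol(o))$ whenever $A(u)^n\vol(u)\le2\hvol(o)$. It follows that $\beta>\hvol(o)$. We show that $\hvol(\eta)\ge\beta$.

Let $v$ and $\chi$ be as in Section \ref{ss:limit}, with $\bK=\overline{\kappa(\eta)}$. Fix $m\geq1$, put $\fa=\fa_m(\chi)$, and take a rational number $0<\theta<(\beta/\hs(\fa))^{1/n}$. Every prime divisor $E$ over $X$ satisfies
\begin{equation}\label{e:twisted}
A(\ord_E)+\ord_E(\fb)/r>\theta\ord_E(\fa).
\end{equation}
If $E$ is centered at $x$, this follows from $\fb\subset\fm$ and $\ord_E(\fa)^n\vol(\ord_E)\le\hs(\fa)$. Otherwise it holds because $(X,D)$ is klt.

After a finite base change, which does not change $(X,D,\fb)$, the ideal $\fa_m(v)$ is defined over $\kappa(\eta)$. Its contraction $\mathfrak A\subset\cO_\cX$ restricts to $\fa$. Take a projective log resolution $\rho\colon\cY\to\cX$ of $(\cX,\cD+X)$, $\cL$ and $\mathfrak A$, and let $Y$ be the strict transform of $X$. Write
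\[
\mathfrak A\cdot\cO_\cY=\cO_\cY(-G),\qquad \cL\cdot\cO_\cY=\cO_\cY(P),\qquad P=r(K_\cY+\Delta),
\]
where $\rho_*\Delta=\cD$. Put $\Theta=\Delta+\rho^*X-Y+\theta G$. By adjunction, the coefficient of a prime divisor $E\subset Y$ in $\Theta|_Y$ is
\[
1-A(\ord_E)-\ord_E(\fb)/r+\theta\ord_E(\fa).
\]
So \eqref{e:twisted} gives $\lfloor\Theta\rfloor|_Y\le0$. We also have
\[
P-\lfloor\Theta\rfloor-Y=K_\cY+\{\Theta\}+(1-1/r)P-\theta G-\rho^*X.
\]
Both $P$ and $-G$ are $\rho$-nef. By relative Kawamata--Viehweg vanishing, the restriction map
\[
\mathcal J:=\rho_*\cO_\cY(P-\lfloor\Theta\rfloor)\longrightarrow\rho_*\cO_Y(P-\lfloor\Theta\rfloor)
\]
is surjective. Its target contains $\cL|_X$, and $\mathcal J\subset\cL$ because $\rho_*\Theta$ is effective. Nakayama's lemma gives $\mathcal J=\cL$ near $x$. Since $\cL$ generates $\cO_\cY(P)$, we conclude that $\lfloor\Theta\rfloor\le0$ over a neighborhood of $x$.

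The sheaf $\cL$ is invertible on the generic fiber. So this says that $(\cX_\eta,\cD_\eta,\mathfrak A^\theta)$ is klt at $\sigma(\eta)$, and hence $A(v)>\theta m$. Letting $\theta$ increase gives $A(v)^n\hs(\fa_m(\chi))/m^n\ge\beta$. As $m\to\infty$, \eqref{e:volmult} and \eqref{e:samevol} give $A(v)^n\vol(v)\ge\beta$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{c:main}]
For (1), apply Theorem \ref{t:main} to $(X\times X,D\times X)\to X$ with the diagonal section. This gives semicontinuity. At a smooth point outside $D$, the order of vanishing shows that $\hvol\le n^n$. So the closed set $\{\hvol\le n^n\}$ is dense, and is all of $X$.

For (2), the inequality holds because every prime is a specialization of $\eta$. For $\epsilon>0$, the set $\{\hvol>\hvol(\eta)-\epsilon\}$ is open and nonempty. It therefore contains all but finitely many primes.
\end{proof}

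\appendix

\section{Approximation by divisorial valuations}\label{s:app}

In characteristic zero, Proposition \ref{p:approx} follows from resolution of singularities. In characteristic $p$, Canton \cite{Can} defined log discrepancies through Cartier operators and compared them with the usual ones, assuming that log resolutions exist. We need an unconditional statement. The argument below uses the Cartier operator and the classical description of valuations on a line by nested discs.

Let $K/\bk$ be finitely generated of transcendence degree $n$. A valuation $w$ of finite discrepancy is \emph{approximable} if there is a net of divisorial or trivial valuations $v_i\to w$ with $\limsup A(v_i;\omega)\le A(w;\omega)$. If this holds for one nonzero form $\omega$, it holds for all. The \emph{Gauss extension} of weight $\rho$ of a valuation $u$ on $L$ is the valuation on $L(z)$ given by $\sum f_jz^j\mapsto\min_j(u(f_j)+j\rho)$.

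\begin{lem}\label{l:gauss}
Let $\bk\subset L\subset K$, and let $z=(z_1,\dots,z_d)$ be a separating transcendence basis of $K/L$, possibly empty. Let $w$ be a valuation on $K$, put $u=w|_L$, and let $\omega\neq0$ be a form of top degree on $L$. Then
\[
A(w;\omega\wedge\dlog z)\ge A(u;\omega).
\]
Equality holds if $d=1$, $K=L(z)$, and $w$ is a Gauss extension of $u$.
\end{lem}

\begin{proof}
For the inequality, restrict the supremum to tuples $(y,z)$ with $y$ in $L$. In the Gauss case, a polynomial $f=\sum f_jz^j$ satisfies
\[
\dlog f=\sum_{f_j\neq0}\frac{f_jz^j}{f}(\dlog f_j+j\dlog z),\qquad w(f_jz^j/f)\ge0.
\]
So every top form $\dlog y'$ on $K$ is a combination of forms $\dlog y\wedge\dlog z$, with $y$ in $L$ and with coefficients of nonnegative value. This gives the reverse inequality.
\end{proof}

Suppose that $\bk$ has characteristic $p$. If $dy\ne0$, each $f\in K$ is uniquely a sum $\sum f_\alpha^py^\alpha$ with $0\le\alpha_i<p$. The Cartier operator on $n$-forms is given by $\mathsf C(f\dlog y)=f_0\dlog y$. It does not depend on $y$, and it commutes with the trace of a finite separable extension.

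\begin{lem}\label{l:cartier}
For every valuation $w$ and every $n$-form $\omega$, we have $A(w;\mathsf C\omega)\ge A(w;\omega)/p$.
\end{lem}

\begin{proof}
We may assume that $w$ has finite discrepancy. By definition $A(w;\dlog y)\ge0$ for all $y$, and for $\epsilon>0$ we can choose $y$ with $A(w;\dlog y)\le\epsilon$. Let $\partial_i=y_i\,\partial/\partial y_i$. Replacing $y_i$ by $f$ multiplies $\dlog y$ by $\partial_if/f$. Hence $w(\partial_if)\ge w(f)-\epsilon$ for all $f$.

Write $\omega=f\dlog y$. Since $f_0^p=\prod_i(1-\partial_i^{p-1})f$, we get
\[
pA(w;\mathsf C\omega)\ge pw(f_0)\ge w(f)-n(p-1)\epsilon\ge A(w;\omega)-\epsilon-n(p-1)\epsilon.
\]
Now let $\epsilon\to0$.
\end{proof}

\begin{lem}\label{l:finite}
Let $K/L$ be finite and separable, and let $w$ be a valuation of finite discrepancy on $K$. If $u=w|_L$ is approximable, then so is $w$.
\end{lem}

\begin{proof}
We may assume that $u$ is nontrivial. Let $w=w_1,\dots,w_d$ be its extensions to $K$, and fix $\epsilon>0$. We first construct an $n$-form $\omega$ on $K$ with
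\begin{equation}\label{e:trace}
A(u;\Tr\omega)\le\epsilon,\qquad A(w;\omega)\ge-\epsilon,\qquad A(w_j;\omega)>\epsilon\quad(j>1).
\end{equation}
Choose $y$ in $L$ with $A(u;\dlog y)\le\epsilon$. The field $K$ is dense in the product of completions $K\otimes_L\widehat L=\prod_j\widehat K_j$. Choose $h_1\in\widehat K_1$ with trace $1$ over $\widehat L$. In characteristic $p$, choose $q=p^e$ with $w(h_1)\ge-q\epsilon$. In characteristic zero take $h_1=1/[\widehat K_1:\widehat L]$ and $q=1$, and read $\mathsf C^e$ as the identity.

Take $h\in K$ so close to $(h_1,0,\dots,0)$ that
\[
u(\Tr h-1)>q\epsilon,\qquad w(h)\ge-q\epsilon,\qquad w_j(h)>q\epsilon\quad(j>1).
\]
Put $\omega=\mathsf C^e(h\dlog y)$. Lemma \ref{l:cartier} gives the last two inequalities of \eqref{e:trace}. It also shows that
\[
\Tr\omega-\dlog y=\mathsf C^e\big((\Tr h-1)\dlog y\big)
\]
satisfies $A(u;\,\cdot\,)>\epsilon$. The ultrametric inequality then gives $A(u;\Tr\omega)=A(u;\dlog y)\le\epsilon$.

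Let $u_i\to u$ be an approximating net, which we may take to be divisorial. Each $u_i$ has an extension $v_i$ to $K$, again divisorial, with
\[
A(v_i;\omega)\le A(u_i;\Tr\omega).
\]
To see this, multiply $\omega$ by an element of $L$ so that $\Tr\omega$ has a simple pole along the divisor of $u_i$. The trace of a regular form under a finite morphism of normal varieties is regular. So $\omega$ must have a pole along some divisor lying above that one.

For $f\in K^\times$, the minimal polynomials of $f$ and $1/f$ over $L$ show that $v_i(f)$ is eventually bounded. So a subnet of $(v_i)$ converges to an extension $w_j$ of $u$. By lower semicontinuity, $A(w_j;\omega)\le\limsup A(v_i;\omega)\le\epsilon$. Now \eqref{e:trace} forces $j=1$ and gives $\limsup A(v_i;\omega)\le A(w;\omega)+2\epsilon$. Since $v_i\to w$ along the subnet, the same bound holds for every $n$-form. As $\epsilon$ is arbitrary, $w$ is approximable.
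\end{proof}

\begin{proof}[Proof of Proposition \ref{p:approx}]
We show by induction on $n$ that every valuation $w$ of finite discrepancy is approximable. This suffices, because a net converging to a nontrivial valuation is eventually nontrivial. The case $n=0$ is clear.

By Lemmas \ref{l:gauss} and \ref{l:finite}, we may assume that $K=L(t)$, where $L$ has transcendence degree $n-1$. The valuation $u=w|_L$ has finite discrepancy by Lemma \ref{l:gauss}, so it is approximable by induction. Every Gauss extension of $u$ is then approximable. Indeed, take the Gauss extensions of an approximating net for $u$, with nonzero rational weights tending to the given weight. These are divisorial, and the equality in Lemma \ref{l:gauss} applies.

Extend $w$ to $\overline L(t)$, and put $\rho_0=\sup_{b\in\overline L}w(t-b)$. For $\rho<\rho_0$, let $\widetilde w$ be the Gauss extension of $w$ of weight $\rho$ in a new variable $z$. Define $w_\rho(f(t))=\widetilde w(f(t+z))$. Then
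\[
w_\rho(t-b)=\min\{\rho,w(t-b)\}\qquad(b\in\overline L),
\]
so $w_\rho\to w$ as $\rho\to\rho_0$. Let $\omega\neq0$ be a top form on $L$. Apply Lemma \ref{l:gauss} to the subfields $L(t+z)$ and $L(t)$ of $L(t,z)$. This gives
\[
A(w_\rho;\omega\wedge dt)\le A(\widetilde w;\omega\wedge d(t+z)\wedge\dlog z)=A(w;\omega\wedge dt).
\]
It therefore suffices to show that $w_\rho$ is approximable for all $\rho<\rho_0$ outside the countable set $\bQ\cdot u(L^\times)$.

The number $\rho$ is a value of $w_\rho$ on $\overline L(t)$. So some positive multiple of $\rho$ equals $w_\rho(\varphi)$ with $\varphi\in L(t)$. We may assume $d\varphi/dt\ne0$. Otherwise the characteristic is $p$, and we replace $\varphi$ by $\varphi(1+tg^p)$ for some $g\in K^\times$ with $w_\rho(tg^p)>0$. Then $L(t)/L(\varphi)$ is finite and separable. The nonzero terms of a polynomial in $\varphi$ over $L$ have distinct values, so $w_\rho|_{L(\varphi)}$ is a Gauss extension of $u$. Lemma \ref{l:finite} shows that $w_\rho$ is approximable.
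\end{proof}

\begin{thebibliography}{ELS03}

\bibitem[Ber90]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[BL21]{BL21} H.~Blum and Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. 23 (2021); arXiv:1802.09658.

\bibitem[Can17]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[Che24]{Che} Z.~Chen, \emph{Stable degeneration of families of klt singularities with constant local volume}, arXiv:2405.19273.

\bibitem[Cut14]{Cut} S.~D.~Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. 264 (2014).

\bibitem[dFM09]{dFM} T.~de Fernex and M.~Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[ELS03]{ELS} L.~Ein, R.~Lazarsfeld and K.~Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. 125 (2003).

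\bibitem[HLQ20]{HLQ} J.~Han, Y.~Liu and L.~Qi, \emph{ACC for local volumes and boundedness of singularities}, arXiv:2011.06509.

\bibitem[HS01]{HS} R.~H\"ubl and I.~Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra 161 (2001).

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem[Liu18]{Liu18} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018).

\bibitem[Mat86]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[Ree89]{Ree} D.~Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), Springer, 1989.

\bibitem[ST21]{ST21} K.~Sato and S.~Takagi, \emph{Arithmetic and geometric deformations of $F$-pure and $F$-regular singularities}, arXiv:2103.03721.

\bibitem[ST22]{ST22} K.~Sato and S.~Takagi, \emph{Deformations of log terminal and semi log canonical singularities}, arXiv:2204.04400.

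\bibitem[Tem16]{Tem} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[TT26]{TT} T.~N.~Trung and H.~L.~Truong, \emph{Normalized volumes and reduction modulo primes}, arXiv:2612.24832.

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\bibitem[Zhu13]{Zhu} Z.~Zhu, \emph{Log canonical thresholds in positive characteristic}, arXiv:1308.5445.

\end{thebibliography}

\end{document}
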